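\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{rmk}[lemma]{Remark}
\newenvironment{ProofOf}[1]{\medskip\noindent{\bfseries Proof of #1. }}{\hfill$\blacksquare$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}\par\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}

\title{Long time behaviour of an undamped panel in a subsonic flow: absence of flutter and selection of the final equilibrium}
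\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a von K\'arm\'an plate set in a rigid wall and exposed to an inviscid potential flow. Such a panel is expected not to flutter at subsonic speeds, but convergence to the equilibria was known only for damped plates. We prove it without any damping, for every Mach number below one and every finite energy solution. In the global energy norm, the flow splits into the steady flow over the plate and a free acoustic wave. We deduce that an isolated equilibrium is stable exactly when it is a local minimizer of the static energy. For generic loads, every solution has a single final equilibrium, and this equilibrium is stable for an open and dense set of initial data. The proof rests on the sign of the Fourier transform of the aerodynamic memory kernel.
\end{abstract}

{\small\noindent{\bf Keywords.} Panel flutter. Von K\'arm\'an plate. Radiation damping.

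\noindent{\bf Math.~Subject Classification.} 74F10, 74K20, 35B40, 76G25.}

\section{Introduction}

\subsection{Presentation of the model}

We investigate the large time dynamics of the standard model of panel flutter
\begin{align}
\label{flow} (\partial_t+U\partial_1)^2\phi&=\Delta_{x,z}\phi, && (x,z)\in\R^3_+=\R^2\times(0,\infty),\\
\label{neu} \partial_z\phi\big|_{z=0}&=(\partial_t+U\partial_1)u, && x\in\R^2,\\
\label{plate} \ddot u+k\dot u+\Delta^2u+f(u)&=p+(\partial_t+U\partial_1)\phi\big|_{z=0}, && x\in\Omega.
\end{align}
A gas fills the half space and moves in the direction $x_1$ with Mach number $U$. Its velocity potential is perturbed by $\phi$. The wall $\{z=0\}$ is rigid, except for an elastic plate which occupies a smooth bounded domain $\Omega\subset\R^2$. The deflection $u$ of the plate is extended by $0$ outside $\Omega$. The edge is clamped ($u=\partial_nu=0$) or hinged ($u=\Delta u=0$). The function $p$ is a static load and $k\geq0$ is a friction coefficient. We are mainly interested in the case $k=0$. The restoring force is that of von K\'arm\'an,
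\begin{equation}\label{vK}
f(u)=-[u,\Theta(u)+\Theta_0],\qquad \Delta^2\Theta(u)=-[u,u],\quad\Theta(u)\in H^2_0(\Omega),
\end{equation}
where $[u,w]=\partial_1^2u\,\partial_2^2w+\partial_2^2u\,\partial_1^2w-2\,\partial_1\partial_2u\,\partial_1\partial_2w$ and $\Theta_0\in W^{2,\infty}(\Omega)$ describes the in-plane load.

The model comes from aeroelasticity \cite{Bol,Dow}. In a supersonic stream a panel may oscillate forever, which is called flutter. In a subsonic stream, a panel held along its whole edge is expected to buckle and come to rest. We refer to \cite{CDLW} for this expectation and for the mathematical questions it raises.

Finite energy solutions have been constructed in \cite{Web,CLW13}. Chueshov, Lasiecka and Webster \cite{CLW14} proved that the plate approaches a compact set of finite dimension, even when $k=0$. Their result also holds for supersonic flows, and it does not exclude periodic or chaotic motion on this set. For $U<1$, convergence to the equilibria has been obtained with thermal dissipation by Ryzhkova \cite{Ryz}, with rotational inertia and strong damping in \cite{CL}, and with a large friction $k$ by Lasiecka and Webster \cite{LW}. The best result we know is due to Balakrishna, Lasiecka and Webster \cite{BLW}. It covers the clamped plate with any $k>0$, for spatially localized flow data, and gives the convergence of the flow in local energy norms.

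All these convergence proofs start from a dissipation integral supplied by the plate, such as $k\int_0^\infty\|\dot u\|^2\ud t<\infty$. When $k=0$ the system is conservative and this information is lost. To our knowledge, it has remained open whether an undamped panel can flutter in a subsonic flow. We prove that it cannot. The sound emitted by the plate is enough to bring it to rest.

\subsection{Statement of the results}

\subsubsection*{Long time behaviour with finite energy data}

Let $V=H^2_0(\Omega)$ for a clamped plate and $V=H^2(\Omega)\cap H^1_0(\Omega)$ for a hinged one, with the norm $\|u\|_V=\|\Delta u\|_{L^2}$. Let $\dot H^1=\{\phi\in L^6(\R^3_+):\nabla\phi\in L^2\}$, and let $\gamma\phi$ be the trace of $\phi$ on $\Omega$. The state $y=(\phi,\dot\phi,u,\dot u)$ lies in
\[\cY=\dot H^1\times L^2(\R^3_+)\times V\times L^2(\Omega).\]
For $0\leq U<1$, the form
\[a(\phi,\psi)=\int_{\R^3_+}\big(\nabla\phi\cdot\nabla\psi-U^2\partial_1\phi\,\partial_1\psi\big)\]
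is coercive on $\dot H^1$. The steady flow $\Phi u\in\dot H^1$ over a plate of shape $u$ is defined by
\begin{equation}\label{Phi}
a(\Phi u,\psi)=-U\langle\partial_1u,\gamma\psi\rangle\qquad\mbox{for all }\psi\in\dot H^1,
\end{equation}
where $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\Omega)$. With $\Pi$ the potential of $f$, the static energy, the acoustic energy and the total energy are
\begin{align}
\label{J}\cJ(u)&=\tfrac12\|u\|_V^2+\Pi(u)-\langle p,u\rangle-\tfrac12a(\Phi u,\Phi u),\\
\nonumber E(\chi,\varpi)&=\tfrac12a(\chi,\chi)+\tfrac12\|\varpi\|^2_{L^2(\R^3_+)},\\
\label{E}\cE(y)&=\tfrac12\|\dot u\|^2+\cJ(u)+E(\phi-\Phi u,\dot\phi).
\end{align}
The stationary solutions are the states $(\Phi u,0,u,0)$ where $u$ belongs to the set $\cN$ of critical points of $\cJ$. We call such a $u$ an equilibrium. A \emph{free wave} is a finite energy solution of \eqref{flow}-\eqref{neu} with $u=0$. Our main result is the following (see Theorem \ref{main} for more general nonlinearities).

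\begin{theo}\label{intro1}
Let $0\leq U<1$, $k\geq0$, $p\in L^2(\Omega)$, and let $f$ be given by \eqref{vK}. For every initial state $y_0\in\cY$, there are a free wave $\phi_+$ and a non empty compact connected set $\cN_+\subset\cN$ such that
\begin{itemize}
\item[(i)] $\displaystyle\lim_{t\to\infty}\big(\|\dot u(t)\|+\mathrm{dist}_V(u(t),\cN_+)\big)=0$,
\item[(ii)] $\displaystyle\lim_{t\to\infty}E\big(\phi(t)-\Phi u(t)-\phi_+(t),\ \dot\phi(t)-\dot\phi_+(t)\big)=0$,
\item[(iii)] $\displaystyle\cE(y_0)=\cJ(u_+)+E(\phi_+,\dot\phi_+)+\int_0^\infty k\|\dot u\|^2\ud t$ for every $u_+\in\cN_+$.
\end{itemize}
\end{theo}

The flow data need not be localized, and the convergence in $(ii)$ holds on the whole half space. In these two respects the theorem goes beyond \cite{BLW} even when $k>0$.

\subsubsection*{Selection of the final equilibrium}

A buckled panel usually has several equilibria. The flow exerts gyroscopic forces, and in a conservative system such forces can stabilize a saddle point of the potential energy. This does not happen here. We call $u\in\cN$ non degenerate when $\cJ''(u)$ has a trivial kernel.

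\begin{theo}\label{intro2}
Make the assumptions of Theorem \ref{intro1}.
\begin{enumerate}
\item Let $u_s$ be an isolated equilibrium. The state $(\Phi u_s,0,u_s,0)$ is Lyapunov stable in $\cY$ if and only if $u_s$ is a local minimizer of $\cJ$.
\item For a residual set of loads $p\in L^2(\Omega)$, all the equilibria are non degenerate. In that case $u(t)$ converges in $V$ to an equilibrium $u_+$ for every $y_0\in\cY$. The data for which $u_+$ is a strict local minimizer of $\cJ$ form an open and dense subset of $\cY$.
\end{enumerate}
\end{theo}

We obtain no rate of convergence, and we do not treat free edges or rotational inertia.

\subsubsection*{The method and its sources}

We adapt an argument of Vavasseur \cite{Vav} for a Vlasov equation coupled to vibrating membranes. In that work the wave equation is solved, and the resulting force is split into an instantaneous part and a memory term acting on the time derivative of the density. The Fourier transform of the memory kernel has a sign. This bounds a quadratic functional of that derivative uniformly in time. A Tauberian theorem then shows that the density is stationary on the omega-limit set.

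For the panel, the instantaneous part gives the last term of \eqref{J}. The work of the memory term is a quadratic form in $\dot u$ with the space-time symbol
\begin{equation}\label{Z}
Z(\tau,\xi)=\frac{\tau-U\xi_1}{\tau}\ \frac{|\tau-U\xi_1|}{\sqrt{(\tau-U\xi_1)^2-|\xi|^2}}\ \mathbf 1_{\{|\xi|<|\tau-U\xi_1|\}}.
\end{equation}
It is non negative for $U<1$, and it changes sign for $U>1$. Two new difficulties appear. First, $Z$ vanishes on an open set, so Wiener's theorem does not apply. We use instead the boundedness of the plate, which lets us recover all the moments of $u$ from its radiation. Second, $f$ is not compact, so energy could escape to high frequencies. We exclude this by a local form of Plancherel's identity and by the energy balance.

Several other ideas are borrowed. Radiation to infinity was used as a substitute for friction by Komech, Spohn and Kunze \cite{KSK}, for a particle coupled to a wave field (see the survey \cite{Kom}). Lemma \ref{elim} is a version of the translation representation of Lax and Phillips \cite{LP}. The damping of fast bending waves by the gas already underlies \cite{CLW14}. That the regularity of the plate makes up for the loss at glancing frequencies was observed in \cite{BLW}. Deducing strong convergence from an energy identity is the method of Ball \cite{Ball}. Theorem \ref{intro2} is in the spirit of the radiation induced instabilities of \cite{HBW}, and of the results of \cite{JLSX} on radial waves with a potential.

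\subsection{Organization of the paper}

Section \ref{sec2} lists our assumptions, expresses the flow in terms of the plate, and gives two estimates on the radiated field. Section \ref{sec3} contains the Cauchy theory and the dissipation estimate. Theorem \ref{intro1} is proved in Section \ref{sec4}, and Theorem \ref{intro2} in Section \ref{sec5}.

\subsection{Notations and conventions}

Functions are real valued, except for Fourier transforms and eigenvectors. We write $(\cdot,\cdot)$ for the scalar product of $L^2(\R^3_+)$. The trace $\gamma$ is bounded from $\dot H^1$ to $L^2(\Omega)$. The extension by zero is bounded from $V$ to $H^s(\R^2)$ for every $s<3/2$.

Functions on $\R^3_+$ are extended evenly in $z$. The variable dual to $(x,z)$ is $\zeta=(\xi,\eta)$. A hat denotes the spatial Fourier transform, with kernel $e^{-i\xi\cdot x}$ on $\R^2$ and $e^{-i(\xi\cdot x+\eta z)}$ on $\R^3$. For a function $w(t,x)$ we set
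\[\tilde w(\tau,\xi)=\iint e^{i\tau t-i\xi\cdot x}w(t,x)\ud x\ud t,\qquad [w]_s^t=\mathbf 1_{[s,t]}\,w,\]
where the indicator acts on the time variable. Finally,
\[\omega(\zeta)=|\zeta|+U\xi_1,\qquad\check\omega(\zeta)=|\zeta|-U\xi_1.\]
Both functions lie between $(1-U)|\zeta|$ and $2|\zeta|$.

\section{Preliminary discussion}\label{sec2}

\subsection{Assumptions and static energy}

We shall use the following hypotheses.
\begin{itemize}
\item[{\bf(H1)}] $0\leq U<1$, $k\geq0$ and $p\in L^2(\Omega)$.
\item[{\bf(H2)}] $f:V\to L^2(\Omega)$ is Lipschitz on bounded sets, and $\langle f(u),w\rangle=\Pi'(u)w$ for some $\Pi\in C^1(V)$.
\item[{\bf(H3)}] $\cJ(u)\to+\infty$ as $\|u\|_V\to\infty$.
\item[{\bf(H4)}] $f\in C^1(V;L^2(\Omega))$.
\end{itemize}
The Fourier transform of \eqref{Phi} reads
\begin{equation}\label{Phihat}
\widehat{\Phi u}(\zeta)=-\frac{2iU\xi_1}{\omega\check\omega}\,\hat u(\xi).
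\end{equation}
Integrating in $\eta$, we find $a(\Phi u,\Phi w)=\langle\Sigma u,w\rangle$, where $\Sigma$ is the Fourier multiplier with symbol $U^2\xi_1^2(|\xi|^2-U^2\xi_1^2)^{-1/2}$. It is bounded from $H^1_0(\Omega)$ to $L^2(\Omega)$. Under {\bf(H1)-(H2)}, on bounded subsets of $V$, the function $\cJ(u)-\frac12\|u\|_V^2$ is therefore Lipschitz for the $L^2$ norm. It follows that
\begin{equation}\label{split}
u_n\rightharpoonup u\mbox{ in }V\quad\Longrightarrow\quad\cJ(u_n)=\cJ(u)+\tfrac12\|u_n-u\|_V^2+o(1).
\end{equation}

\begin{proposition}\label{vKok}
Under {\bf(H1)}, the force \eqref{vK} satisfies {\bf(H2)-(H4)}.
\end{proposition}

\begin{ProofOf}{Proposition \ref{vKok}}
We use two known facts, see \cite{FHLT} and \cite[Sections 1.4 and 1.5]{CL}. First, the solution $\Theta\in H^2_0(\Omega)$ of $\Delta^2\Theta=-[u,w]$ satisfies $\|\Theta\|_{W^{2,\infty}}\leq C\|u\|_{H^2}\|w\|_{H^2}$. Second, for every $\epsilon>0$ there is $C_\epsilon$ such that
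\[\|u\|_{H^1}^2\leq\epsilon\big(\|\Delta u\|^2+\|\Delta\Theta(u)\|^2\big)+C_\epsilon\qquad\mbox{for all }u\in H^2(\Omega)\cap H^1_0(\Omega).\]
By the first fact, $f$ is a continuous polynomial map from $V$ to $L^2(\Omega)$. Its potential is
\[\Pi(u)=\tfrac14\|\Delta\Theta(u)\|^2-\tfrac12\langle[\Theta_0,u],u\rangle.\]
This gives {\bf(H2)} and {\bf(H4)}. An integration by parts yields $|\langle[\Theta_0,u],u\rangle|\leq C\|u\|^2_{H^1}$. Hence
\[\cJ(u)\geq\tfrac12\|\Delta u\|^2+\tfrac14\|\Delta\Theta(u)\|^2-C(1+\|u\|_{H^1}^2),\]
and {\bf(H3)} follows from the second fact.
\end{ProofOf}

The hypotheses also hold for Berger's force $f(u)=(c-\|\nabla u\|^2)\Delta u$, with $c\in\R$.

\subsection{Elimination of the flow}

The weak form of \eqref{flow}-\eqref{plate} is the following. For all $\psi\in H^1(\R^3_+)$ and $w\in V$, in the sense of distributions in time,
\begin{align}
\label{wflow}&\frac{\mathrm d}{\mathrm dt}\Big((\dot\phi+2U\partial_1\phi,\psi)+\langle u,\gamma\psi\rangle\Big)+a(\phi,\psi)+U\langle\partial_1u,\gamma\psi\rangle=0,\\
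\label{wplate}&\frac{\mathrm d}{\mathrm dt}\langle\dot u+ku-\gamma\phi,w\rangle+\langle\Delta u,\Delta w\rangle+\langle f(u)-p,w\rangle+U\langle\gamma\phi,\partial_1w\rangle=0.
\end{align}
To solve \eqref{wflow}, we introduce an ellipse and a weight,
\[\cO=\{\nu\in\R^2:\ |\nu|+U\nu_1<1\},\qquad m(\nu)=\frac{(1-U\nu_1)^2}{\sqrt{(1-U\nu_1)^2-|\nu|^2}}.\]
The set $\cO$ is bounded and contains the disc $\cO_0=\{|\nu|<1/2\}$. On $\cO$ we have $m\geq1-U\nu_1\geq1/2$. Let $\cH$ be the Hilbert space of functions $h(r,\nu)$ on $\R\times\cO$ with the norm
\[\|h\|_\cH^2=\frac1{4\pi^2}\int_\cO\int_\R|h(r,\nu)|^2\,m(\nu)\ud r\ud\nu.\]
For $w\in L^2_{loc}(\R;L^2(\Omega))$ we define
\[\cR w(r,\nu)=\int_\Omega w(r+\nu\cdot x,x)\ud x,\qquad\cK w=\partial_r\cR w,\]
where the derivative is taken in the sense of distributions. These operators have a finite memory $L=\sup\{|\nu\cdot x|:\nu\in\cO,\ x\in\Omega\}$:
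\begin{equation}\label{loc}
w=0\ \mbox{ for }t\in(t_1-L,t_2+L)\quad\Longrightarrow\quad\cK w=0\ \mbox{ for }r\in(t_1,t_2).
\end{equation}
When $w$ has compact support, Fubini's theorem gives
\begin{equation}\label{slice}
\int_\R e^{i\tau r}\,\cK w(r,\nu)\ud r=-i\tau\,\tilde w(\tau,\tau\nu).
\end{equation}

\begin{lemma}\label{elim}
Assume {\bf(H1)}. There is a linear bijection $\cT:\dot H^1\times L^2(\R^3_+)\to\cH$ with $\|\cT(\chi,\varpi)\|_\cH^2=E(\chi,\varpi)$ and the following property. If $(\phi,\dot\phi,u,\dot u)\in C(\R_+;\cY)$ satisfies \eqref{wflow}, then the profile
\[H(t)(r,\nu):=\cT\big(\phi(t)-\Phi u(t),\dot\phi(t)\big)(r-t,\nu)\]
is given by
\begin{equation}\label{duh}
H(t)=H(0)+\cK[\dot u]_0^t.
\end{equation}
Moreover, for every compactly supported $w\in L^2(\R\times\Omega)$, we have in $[0,+\infty]$
\begin{equation}\label{normK}
\|\cK w\|_\cH^2=\frac1{(2\pi)^3}\int_{\R^3}\frac{|\zeta|}{\omega}\,|\tilde w(\omega(\zeta),\xi)|^2\ud\zeta.
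\end{equation}
\end{lemma}

In particular, a free wave has a constant profile, and every element of $\cH$ is the profile of a free wave. Since translates of a function of $\cH$ tend weakly to $0$, so does every free wave as $t\to\infty$. Note also that \eqref{slice} gives $\|\cK w\|_\cH^2=(2\pi)^{-3}\int Z|\tilde w|^2$, with $Z$ as in \eqref{Z}.

\begin{ProofOf}{Lemma \ref{elim}}
\step{First step: normal modes.}
Given $(\chi,\varpi)$, we set
\[b=\hat\varpi-i\check\omega\hat\chi,\qquad\beta=-\frac{\omega}{2|\zeta|}\,b.\]
Since $\overline{b(-\zeta)}=\hat\varpi(\zeta)+i\omega\hat\chi(\zeta)$, the map $(\chi,\varpi)\mapsto\beta$ is a real linear bijection onto the complex functions of $L^2(\R^3)$ which are even in $\eta$. We expand $\frac\omega{|\zeta|}|b|^2$ and symmetrize under $\zeta\mapsto-\zeta$. The cross term is odd and disappears. As $\omega+\check\omega=2|\zeta|$, we are left with
\[\int_{\R^3}\frac\omega{|\zeta|}|b|^2\ud\zeta=\int_{\R^3}\big(|\hat\varpi|^2+\omega\check\omega|\hat\chi|^2\big)\ud\zeta=4(2\pi)^3E(\chi,\varpi).\]
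In terms of $\beta$, this is
\begin{equation}\label{Ebeta}
E(\chi,\varpi)=\frac1{(2\pi)^3}\int_{\R^3}\frac{|\zeta|}\omega|\beta|^2\ud\zeta.
\end{equation}

\step{Second step: definition of $\cT$.}
On $\{\eta>0\}$ we use the variables $\tau=\omega(\zeta)>0$ and $\nu=\xi/\tau\in\cO$. Then
\[|\zeta|=\tau(1-U\nu_1),\qquad\eta=\tau\sqrt{(1-U\nu_1)^2-|\nu|^2},\qquad\frac{|\zeta|}\omega\ud\zeta=\tau^2m(\nu)\ud\tau\ud\nu.\]
We define $h=\cT(\chi,\varpi)$ as the real function such that $\int e^{i\tau r}h(r,\nu)\ud r=-i\tau\beta(\zeta)$ for $\tau>0$. Plancherel's theorem gives $\int|h|^2\ud r=\frac1\pi\int_0^\infty\tau^2|\beta|^2\ud\tau$. Hence $\cT$ is bijective and $\|h\|_\cH^2$ equals the right hand side of \eqref{Ebeta}. By \eqref{slice}, the same computation with $\beta(\zeta)=\tilde w(\omega(\zeta),\xi)$ proves \eqref{normK}.

\step{Third step: time evolution.}
For the even extension of $\phi$, equation \eqref{wflow} means
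\[(\partial_t+U\partial_1)^2\phi-\Delta_{x,z}\phi=-2(\partial_t+U\partial_1)u\otimes\delta_{z=0}.\]
After a Fourier transform, we get $(\partial_t+i\omega)(\partial_t-i\check\omega)\hat\phi=-2(\partial_t+iU\xi_1)\hat u$. We take $(\chi,\varpi)=(\phi-\Phi u,\dot\phi)$. By \eqref{Phihat}, $b=(\partial_t-i\check\omega)\hat\phi+2U\xi_1\hat u/\omega$. The terms containing $\hat u$ without a time derivative cancel, and we obtain
\[(\partial_t+i\omega)b=-\frac{2|\zeta|}\omega\,\partial_t\hat u,\qquad\mbox{that is}\qquad(\partial_t+i\omega)\beta=\partial_t\hat u.\]
This is a linear differential equation in $L^2(K)$, for every compact set $K\subset\R^3\setminus\{0\}$. Therefore $e^{i\omega t}\beta(t)=\beta(0)+\tilde w(\omega,\xi)$ with $w=[\dot u]_0^t$. Multiplying $\beta$ by $e^{i\omega t}$ amounts to changing $h(r,\nu)$ into $h(r-t,\nu)$. Thus \eqref{duh} follows from \eqref{slice}.
\end{ProofOf}

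\subsection{Two estimates on the radiated field}

The first point of the next lemma shows that $\cK$ sees all the frequencies in a cone around the $\tau$ axis. The second one controls the field created by switching a source on abruptly. We set
\[\cG(w)=\int_{|\tau|\leq6|\xi|}(1+|\xi|)^{1/2}\,|\tilde w(\tau,\xi)|^2\ud\tau\ud\xi.\]

\begin{lemma}\label{two}
Assume {\bf(H1)}. Let $w,w'\in L^2(\R\times\Omega)$ vanish for $|t|>T$. Then
\begin{itemize}
\item[(i)] $\displaystyle\frac1{4\pi^2}\int_{\R\times\cO_0}\cK w\;\cK w'\ud r\ud\nu=\frac1{(2\pi)^3}\int_{|\tau|>2|\xi|}\tilde w\,\overline{\tilde w'}\ud\tau\ud\xi$,
\item[(ii)] $\displaystyle\int_{-T}^T\big\|\cK[w]_s^\infty\big\|_\cH^2\ud s\leq C\big(\|w\|_{L^2}^2+\cG(w)\big)$, where $C$ depends only on $T$ and $U$.
\end{itemize}
\end{lemma}

\begin{ProofOf}{Lemma \ref{two}}
Point $(i)$ follows from \eqref{slice}, Plancherel's theorem in $r$, and the change of variables $\xi=\tau\nu$, for which $\mathrm d\xi=\tau^2\ud\nu$.

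For $(ii)$, we apply \eqref{normK} to $[w]_s^\infty$. When $|s|\leq T$,
\[\Big|\int_s^\infty e^{i\omega t}\hat w(t,\xi)\ud t\Big|=\Big|\int_0^{2T}e^{i\omega\sigma}\hat w(s+\sigma,\xi)\ud\sigma\Big|.\]
The last integral is a convolution in $s$. Its multiplier $\int_0^{2T}e^{i(\omega-\tau)\sigma}\ud\sigma$ is bounded by $C(1+(\tau-\omega)^2)^{-1/2}$. By Plancherel's theorem in $s$, the left hand side of $(ii)$ is at most
\[C\int I(\tau,\xi)\,|\tilde w(\tau,\xi)|^2\ud\tau\ud\xi,\qquad I(\tau,\xi)=\int_\R\frac{\mathrm d\eta}{1+(\tau-\omega(\xi,\eta))^2}.\]
We fix $\xi$. The function $\varrho\mapsto(\varrho^2-|\xi|^2)^{1/2}$ is concave on $[|\xi|,\infty)$. Hence the set of $\eta$ for which $\omega(\xi,\eta)$ lies in a given interval of length one has measure at most $2(2|\xi|+1)^{1/2}$. Summing over such intervals gives $I\leq C(1+|\xi|)^{1/2}$.

It remains to check that $I\leq C$ when $|\tau|>6|\xi|$. If $|\eta|\leq|\xi|$, then $\omega\leq3|\xi|$ and $|\tau-\omega|\geq3|\xi|$. This region contributes at most $2|\xi|/(1+9|\xi|^2)\leq1$. If $|\eta|\geq|\xi|$, then $|\partial_\eta\omega|\geq1/\sqrt2$. This region contributes at most $2\sqrt2\,\pi$.
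\end{ProofOf}

\section{Existence theory and dissipation estimate}\label{sec3}

\subsection{Main result}

In the whole paper, a solution is a semigroup (mild) solution, as in \cite{Web,CLW13}. We recall the construction below because our flow data belong to the homogeneous space $\dot H^1$. For $y=(\phi,\varpi,u,v)\in\cY$ we introduce
\[\cL(y)=\cE(y)-\big\|\mathbf 1_{\{r<-L\}}\,\cT(\phi-\Phi u,\varpi)\big\|_\cH^2.\]
This is the total energy minus that of the waves which have left the plate for good. It is continuous on $\cY$, and $\cJ(u)\leq\cL(y)\leq\cE(y)$.

\begin{theo}\label{exist}
Assume {\bf(H1)-(H2)}.
\begin{enumerate}
\item Every $y_0\in\cY$ launches a unique maximal solution. It is continuous with values in $\cY$, and it satisfies \eqref{wflow}, \eqref{wplate} and
\begin{equation}\label{energy}
\cE(y(t))+\int_0^tk\|\dot u\|^2\ud s=\cE(y_0).
\end{equation}
Under {\bf(H3)} it is global and bounded, and the maps $\cS(t):y_0\mapsto y(t)$ are continuous and open.
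\item For every global bounded solution, the function $F=\cK[\dot u]_0^\infty$ belongs to $\cH$. Set
\[H_+=H(0)+F,\qquad R(t)=H_+-H(t)=\cK[\dot u]_t^\infty,\qquad\ell=\lim_{t\to\infty}\cE(y(t))-\|H_+\|_\cH^2.\]
Then $\cL(y(t))$ is non increasing and tends to $\ell$, and
\begin{equation}\label{limit}
\lim_{t\to\infty}\Big(\tfrac12\|\dot u(t)\|^2+\cJ(u(t))+\|R(t)\|_\cH^2\Big)=\ell.
\end{equation}
\end{enumerate}
\end{theo}

The property $F\in\cH$ replaces the dissipation integral of the damped theory. It is the counterpart of the key estimate of \cite{Vav}. Under {\bf(H3)}, the proof gives the explicit bound
\[\int_L^\infty\!\!\int_\cO\Big|\partial_r^2\int_\Omega u(r+\nu\cdot x,x)\ud x\Big|^2m(\nu)\ud\nu\ud r\leq16\pi^2\big(\cE(y_0)-\inf\cJ\big).\]

\subsection{Cauchy theory}

\begin{ProofOf}{Theorem \ref{exist}-1)}
Let $X=\dot H^1\times V$, $X_1=L^2(\R^3_+)\times L^2(\Omega)$ and $X_0=X\cap X_1$. We identify $\cY$ with $X\times X_1$. For $q=(\phi,u)$ and $q'=(\psi,w)$ we set
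\begin{align*}
\mathfrak a(q,q')&=a(\phi,\psi)+U\langle\partial_1u,\gamma\psi\rangle+U\langle\gamma\phi,\partial_1w\rangle+\langle\Delta u,\Delta w\rangle+\Lambda\langle u,w\rangle,\\
\mathfrak g(q,q')&=2U(\partial_1\phi,\psi)+\langle u,\gamma\psi\rangle-\langle\gamma\phi,w\rangle.
\end{align*}
The form $\mathfrak g$ is bounded and skew on $X_0$. By \eqref{Phi},
\[\mathfrak a(q,q)=a(\phi-\Phi u,\phi-\Phi u)+\|u\|_V^2-\langle\Sigma u,u\rangle+\Lambda\|u\|^2.\]
We fix $\Lambda$ so large that $\mathfrak a$ is coercive on $X$. We equip $\cY$ with the equivalent norm $\|(q,v)\|_*^2=\mathfrak a(q,q)+\|v\|_{X_1}^2$. Equations \eqref{wflow}-\eqref{wplate} read
\[\frac{\mathrm d}{\mathrm dt}\big((\dot q,q')_{X_1}+\mathfrak g(q,q')\big)+\mathfrak a(q,q')=\langle N,w\rangle,\qquad N=\Lambda u-f(u)+p-k\dot u.\]

We define $\mathcal A(q,v)=(v,-e)$ whenever $(q,v)\in X\times X_0$ and $e\in X_1$ satisfy $\mathfrak a(q,\cdot)+\mathfrak g(v,\cdot)=(e,\cdot)_{X_1}$ on $X_0$. For $y=(q,v)$ in this domain, $(\mathcal Ay,y)_*=-\mathfrak g(v,v)=0$. For $\epsilon=\pm1$, the equation $(1-\epsilon\mathcal A)(q,v)=(q_0,v_0)$ amounts to $q=q_0+\epsilon v$ and
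\[(v,\cdot)_{X_1}+\mathfrak a(v,\cdot)+\epsilon\,\mathfrak g(v,\cdot)=(v_0,\cdot)_{X_1}-\epsilon\,\mathfrak a(q_0,\cdot)\qquad\mbox{on }X_0.\]
It is solvable by the Lax--Milgram theorem. Hence $\mathcal A$ generates a group of isometries.

The term $N$ is Lipschitz on bounded subsets of $\cY$. The Duhamel formula thus has a unique maximal solution, forward and backward in time, which depends continuously on the data. This solution satisfies the weak formulation and the identity $\frac{\mathrm d}{\mathrm dt}\frac12\|y\|_*^2=\langle N,\dot u\rangle$. Indeed, both hold when the data are in the domain of $\mathcal A$ and $N$ is a given $C^1$ function of time, and both pass to the limit. A mollification in time shows that $\frac{\mathrm d}{\mathrm dt}\Pi(u)=\langle f(u),\dot u\rangle$, and \eqref{energy} follows.

Under {\bf(H3)}, the sublevel sets of $\cE$ are bounded, so the solution is global and bounded. Finally, states close to $y(t)$ can be continued backward to time $0$, where they are close to $y_0$. Hence $\cS(t)$ is open.
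\end{ProofOf}

\subsection{The dissipation estimate}

\begin{ProofOf}{Theorem \ref{exist}-2)}
Since the solution is bounded, $c=\sup_t\|H(t)\|_\cH$ is finite. Under {\bf(H3)}, $c^2\leq\cE(y_0)-\inf\cJ$. By \eqref{duh}, $\|\cK[\dot u]_0^t\|_\cH\leq2c$ for all $t$. By \eqref{loc}, $\cK[\dot u]_0^t$ coincides with $F$ for $r<t-L$. Letting $t\to\infty$, we get $\|F\|_\cH\leq2c$.

The energy $\cE(y(t))$ is non increasing and bounded, so it has a limit. The function $R(t)$ is bounded in $\cH$ and vanishes for $r<t-L$. It therefore tends weakly to $0$, and
\[E(\phi-\Phi u,\dot\phi)=\|H_+-R(t)\|_\cH^2=\|H_+\|_\cH^2+\|R(t)\|_\cH^2+o(1).\]
Together with \eqref{E}, this proves \eqref{limit}. Since $H(t)=H_+$ for $r<t-L$, we also have
\[\cL(y(t))=\cE(y(t))-\|\mathbf 1_{\{r<t-L\}}H_+\|_\cH^2,\]
which is non increasing and tends to $\ell$.
\end{ProofOf}

\section{Long time behaviour}\label{sec4}

The following theorem contains Theorem \ref{intro1}, by Proposition \ref{vKok} and Theorem \ref{exist}. We state it without {\bf(H3)} because we shall also apply it to a linearized system.

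\begin{theo}\label{main}
Assume {\bf(H1)-(H2)}, and consider a global bounded solution. Let $\phi_+$ be the free wave with profile $H_+$, and let $\cN_+$ be the omega-limit set of $u(t)$ in $V$. Then $\cN_+$ is a non empty compact connected subset of $\cN$, on which $\cJ$ equals $\ell$. Properties $(i)$-$(iii)$ of Theorem \ref{intro1} hold.
\end{theo}

\begin{rmk}
In the variables $(x_1-Ut,x_2,z)$, a free wave solves the usual wave equation. By Huygens' principle and density, its energy in any fixed ball tends to $0$, because $U<1$. Hence $(\phi-\Phi u,\dot\phi)$ tends to $0$ in local energy norms, which is the conclusion obtained in \cite{LW,BLW} for damped plates.
\end{rmk}

The proof has three parts. We first show that the weak limits of the motion are constant in time. We then obtain strong convergence in time average. Finally, \eqref{limit} removes the average.

In the rest of this section we fix a global bounded solution and a sequence $t_n\to\infty$. We set $u^n(t)=u(t_n+t)$ and $F^n(r,\nu)=F(t_n+r,\nu)$. Since $F\in\cH$ and $m\geq1/2$, we have for every $T>0$
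\begin{equation}\label{Fn}
\lim_{n\to\infty}\|F^n\|_{L^2((-T,T)\times\cO)}=0.
\end{equation}
For $n$ large, $F^n=\cK\dot u^n=\partial_r^2\cR u^n$ on $(-T,T)\times\cO$, by \eqref{loc}.

\subsection{Characterization of the weak limits}

\begin{lemma}\label{weak}
There are a subsequence and an element $u^*\in V$, independent of time, such that $u^n\to u^*$ in $C([-T,T];H^{5/4}(\R^2))$ for every $T>0$.
\end{lemma}

\begin{ProofOf}{Lemma \ref{weak}}
\step{First step: compactness.}
The functions $u^n$ are uniformly bounded in $V$, hence in $H^{4/3}(\R^2)$. They are uniformly Lipschitz in time with values in $L^2(\Omega)$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges in the stated spaces to a function $u^*$, defined on $\R$ and bounded in $V$.

\step{Second step: the limit is constant.}
Let $\theta\in C_c^\infty(\R)$. For $n$ large and almost every $\nu\in\cO$,
\[\int_\R\theta(r)F^n(r,\nu)\ud r=\iint\theta''(t-\nu\cdot x)\,u^n(t,x)\ud x\ud t.\]
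The left hand side tends to $0$ in $L^2(\cO)$ by \eqref{Fn}. The right hand side converges uniformly in $\nu$. Thus the smooth function
\[\nu\mapsto\iint\theta''(t-\nu\cdot x)\,u^*(t,x)\ud x\ud t\]
vanishes on $\cO$. We apply $\partial_\nu^\alpha$ at $\nu=0$, for an arbitrary multi-index $\alpha$, and we get
\[\int_\R\theta^{(|\alpha|+2)}(t)\Big(\int_\Omega x^\alpha u^*(t,x)\ud x\Big)\ud t=0.\]
As $\theta$ is arbitrary, the moment $\int_\Omega x^\alpha u^*(t,x)\ud x$ is a polynomial in $t$. It is bounded on $\R$, so it is constant. Polynomials are dense in $L^2(\Omega)$, hence $u^*$ does not depend on $t$.
\end{ProofOf}

\subsection{Strong convergence in time average}

\begin{lemma}\label{mean}
Along the subsequence given by Lemma \ref{weak},
\[\lim_{n\to\infty}\int_0^1\Big(\|\dot u^n(s)\|^2+\|u^n(s)-u^*\|_V^2+\|R(t_n+s)\|_\cH^2\Big)\ud s=0.\]
\end{lemma}

\begin{ProofOf}{Lemma \ref{mean}}
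We set $d_n=u^n-u^*$. Since $u^*$ is constant, $\dot d_n=\dot u^n$.

\step{Step 1: the frequencies $|\tau|\leq6|\xi|$.}
For $\theta\in C_c^\infty(\R)$, the space-time Fourier transform of $\theta\dot u^n$ is $-i\tau\,\widetilde{\theta d_n}-\widetilde{\theta'd_n}$. Therefore Lemma \ref{weak} gives
\begin{equation}\label{G0}
\cG(\theta\dot u^n)\leq C\int_\R(\theta^2+\theta'^2)\,\|d_n\|^2_{H^{5/4}(\R^2)}\ud t\longrightarrow0.
\end{equation}

\step{Step 2: the velocity.}
Let $\theta\in C_c^\infty(-T,T)$ be non negative, and let $\theta_1\in C_c^\infty(\R)$ be equal to $1$ on $[-T-2L,T+2L]$. We set $w_n=\theta\dot u^n$ and $w_n'=\theta_1\dot u^n$. By Plancherel's theorem and Lemma \ref{two}-$(i)$,
\[\int_\R\theta\|\dot u^n\|^2\ud t=\frac1{(2\pi)^3}\int_{|\tau|\leq2|\xi|}\tilde w_n\overline{\tilde w_n'}\ud\tau\ud\xi+\frac1{4\pi^2}\int_{\R\times\cO_0}\cK w_n\,\cK w_n'\ud r\ud\nu.\]
The first term tends to $0$ by \eqref{G0}. In the second one, $\cK w_n$ is supported in $|r|<T+L$. On this set, \eqref{loc} shows that $\cK w_n'=F^n$ for $n$ large. Moreover, Lemma \ref{two}-$(i)$ gives $\|\cK w_n\|_{L^2(\R\times\cO_0)}\leq2\pi\|w_n\|_{L^2}$, which is bounded. The second term thus tends to $0$ by \eqref{Fn}. We have proved
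\begin{equation}\label{vel}
\dot u^n\to0\quad\mbox{in }L^2((-T,T)\times\Omega)\ \mbox{ for every }T>0.
\end{equation}

\step{Step 3: the bending energy.}
Let $\phi^n(t)=\phi(t_n+t)$. By density, \eqref{wplate} implies, for $n$ large,
\begin{equation}\label{test}
\int_\R\langle\Delta u^n,\Delta\varphi\rangle\ud t=\int_\R\Big(\langle\dot u^n+ku^n-\gamma\phi^n,\dot\varphi\rangle+\langle p-f(u^n),\varphi\rangle-U\langle\gamma\phi^n,\partial_1\varphi\rangle\Big)\ud t
\end{equation}
for all $\varphi\in C(\R;V)\cap C^1(\R;L^2(\Omega))$ supported in a fixed bounded interval. We take $\varphi=\theta d_n$ with $\theta\geq0$. By Lemma \ref{weak} and \eqref{vel}, the functions $\varphi$, $\partial_1\varphi$ and $\dot\varphi$ tend to $0$ in $L^2(\R\times\Omega)$. The functions $\dot u^n$, $u^n$, $\gamma\phi^n$ and $f(u^n)$ are uniformly bounded in $L^2(\Omega)$. Hence $\int\theta\langle\Delta u^n,\Delta d_n\rangle\ud t\to0$. Since $d_n(t)$ is bounded and tends weakly to $0$ in $V$, we also have $\int\theta\langle\Delta u^*,\Delta d_n\rangle\ud t\to0$. Subtracting, we get $\int\theta\|d_n\|_V^2\ud t\to0$.

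\step{Step 4: the remainder of the flow.}
We now choose $\theta=1$ on $[0,2+2L]$, and we set again $w_n=\theta\dot u^n$. Let $s\in[0,1]$. By \eqref{loc}, the function $R(t_n+s)$ coincides with $F$ for $r>t_n+1+L$. For $r<t_n+2+L$, it coincides with $(\cK[w_n]_s^\infty)(r-t_n,\nu)$. Lemma \ref{two}-$(ii)$ yields
\[\int_0^1\|R(t_n+s)\|_\cH^2\ud s\leq\|\mathbf 1_{\{r>t_n\}}F\|_\cH^2+C\big(\|w_n\|_{L^2}^2+\cG(w_n)\big).\]
The right hand side tends to $0$, by \eqref{G0}, \eqref{vel} and the fact that $F\in\cH$.
\end{ProofOf}

\subsection{Conclusion}

\begin{ProofOf}{Theorem \ref{main}}
\step{First step: removing the time average.}
We integrate the quantity in \eqref{limit} over $[t_n,t_n+1]$. The function $\cJ$ is Lipschitz on bounded subsets of $V$, so Lemma \ref{mean} gives $\ell=\cJ(u^*)$. We now use \eqref{limit} at the times $t_n$ themselves. Since $u(t_n)\rightharpoonup u^*$ in $V$, we deduce from \eqref{split} that
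\[\tfrac12\|\dot u(t_n)\|^2+\tfrac12\|u(t_n)-u^*\|_V^2+\|R(t_n)\|_\cH^2\longrightarrow\ell-\cJ(u^*)=0.\]
Every sequence of times tending to infinity has a subsequence with this property. Consequently $\|\dot u(t)\|\to0$ and $\|R(t)\|_\cH\to0$, and the continuous curve $u(t)$ is relatively compact in $V$. Its omega-limit set $\cN_+$ is therefore non empty, compact and connected, and it attracts $u(t)$. Moreover $\cJ=\ell$ on $\cN_+$. This proves $(i)$.

By Lemma \ref{elim}, the quantity in $(ii)$ is exactly $\|H(t)-H_+\|_\cH^2=\|R(t)\|_\cH^2$. This proves $(ii)$. Since $E(\phi_+,\dot\phi_+)=\|H_+\|_\cH^2$, point $(iii)$ follows from \eqref{energy} and the definition of $\ell$.

\step{Second step: the limits are equilibria.}
Let $u(t_n)\to u^*\in\cN_+$. For each fixed $t$, we have $\|u^n(t)-u(t_n)\|\to0$ because $\dot u\to0$. By compactness, $u^n(t)\to u^*$ in $V$. By $(ii)$ and the weak decay of free waves, $\phi^n(t)\rightharpoonup\Phi u^*$ in $\dot H^1$. We pass to the limit in \eqref{test} with $\varphi=\theta(t)w$, where $w\in V$ and $\int\theta=1$. The term containing $\dot\varphi$ disappears because $\int\theta'=0$, and we get
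\[\langle\Delta u^*,\Delta w\rangle+\langle f(u^*)-p,w\rangle+U\langle\gamma\Phi u^*,\partial_1w\rangle=0.\]
By \eqref{Phi}, the last term equals $-a(\Phi u^*,\Phi w)$. Hence $\cJ'(u^*)=0$.
\end{ProofOf}

\section{Application: selection of the final equilibrium}\label{sec5}

\subsection{Main result}

Theorem \ref{intro2} is a particular case of the following statement.

\begin{theo}\label{select}
Assume {\bf(H1)-(H3)}.
\begin{enumerate}
\item Let $u_s$ be isolated in $\cN$, and let $y_s=(\Phi u_s,0,u_s,0)$. If $u_s$ is a local minimizer of $\cJ$, then $y_s$ is Lyapunov stable, and the data for which $u(t)\to u_s$ form an open set containing $y_s$. Otherwise $y_s$ is unstable.
\item Under {\bf(H4)}, the loads $p$ for which all the equilibria are non degenerate form a residual subset of $L^2(\Omega)$.
\item Assume {\bf(H4)} and suppose that all the equilibria are non degenerate. Then $u(t)$ has a limit in $V$ for every $y_0\in\cY$. This limit is a strict local minimizer of $\cJ$ for an open and dense set of data.
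\end{enumerate}
\end{theo}

The density requires a growing mode at each saddle point. Under {\bf(H4)}, the linearization at $u_s\in\cN$ is the system \eqref{flow}-\eqref{plate} with $p=0$ and with $f$ replaced by $B=f'(u_s)$. This system satisfies {\bf(H1)-(H2)}. It defines a linear semigroup $M(t)$ on $\cY$, with the energy
\[Q(y)=\tfrac12\|\dot u\|^2+\tfrac12\cJ''(u_s)(u,u)+E(\phi-\Phi u,\dot\phi).\]
As an operator on $V$, the Hessian $\cJ''(u_s)$ is a compact perturbation of the identity. If $u_s$ is non degenerate, this operator is invertible and $u_s$ is isolated in $\cN$. Then either $\cJ''(u_s)$ is coercive and $u_s$ is a strict local minimizer, or $\cJ''(u_s)$ has a finite number $\kappa\geq1$ of negative eigenvalues. In the second case we call $u_s$ a saddle.

\begin{lemma}\label{mode}
Assume {\bf(H1)}, {\bf(H2)} and {\bf(H4)}, and let $u_s$ be a saddle. The spectrum of $M(1)$ outside the closed unit disc is non empty and consists of isolated eigenvalues of finite multiplicity.
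\end{lemma}

\subsection{Growing modes}

We use the following classical theorem \cite[Section 11]{IKL}. Let $Q$ be a Hermitian form on a complex Hilbert space, given by a bounded invertible operator whose negative spectral subspace has finite dimension $\kappa\geq1$. If a bounded operator $M$ satisfies $Q(My)\leq Q(y)$ for all $y$, then $M$ has an invariant subspace of dimension $\kappa$ on which all its eigenvalues have modulus at least one.

\begin{ProofOf}{Lemma \ref{mode}}
For $\Lambda$ large, $Q(y)+\frac\Lambda2\|u\|^2$ is the square of an equivalent norm on $\cY$. It is the energy of the system in which $B$ is replaced by $B+\Lambda$. By \eqref{energy}, the semigroup of that system is contractive for this norm. Its generator differs from that of $M(t)$ by the compact operator $y\mapsto(0,0,0,\Lambda u)$. By the Duhamel formula, $M(1)$ is the sum of a contraction and a compact operator. Outside the closed unit disc, its spectrum thus consists of isolated eigenvalues of finite multiplicity.

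By \eqref{energy}, $Q(M(1)y)\leq Q(y)$. The theorem quoted above, applied in the complexification of $\cY$, gives $y\neq0$ and $|\mu|\geq1$ with $M(1)y=\mu y$. Suppose that $|\mu|=1$. The real and imaginary parts of $M(t)y$ are then global bounded solutions of the linearized system, whose only equilibrium is $0$. By Theorem \ref{main} and the weak decay of free waves, they tend weakly to $0$ in $\cY$. Hence $\mu^ny\rightharpoonup0$, which is impossible. Therefore $|\mu|>1$.
\end{ProofOf}

\subsection{Stability and generic behaviour}

\begin{ProofOf}{Theorem \ref{select}}
\step{Proof of 1).}
Suppose first that $u_s$ is a local minimizer. Let $\epsilon>0$ be so small that $u_s$ minimizes $\cJ$ in the ball of radius $2\epsilon$ around $u_s$, and is the only equilibrium in this ball. We claim that
\[j_\epsilon:=\inf\{\cJ(u):\|u-u_s\|_V=\epsilon\}>\cJ(u_s).\]
Otherwise, take a minimizing sequence on the sphere which converges weakly to some $u'$. Since $\cJ(u')\geq\cJ(u_s)$, the convergence is strong by \eqref{split}. Then $u'$ is another local minimizer, at distance $\epsilon$ from $u_s$, which is a contradiction.

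Consider a solution which satisfies, at some time $T$,
\begin{equation}\label{trap}
\|u(T)-u_s\|_V<\epsilon,\qquad\cL(y(T))<j_\epsilon.
\end{equation}
For $t\geq T$ we have $\cJ(u(t))\leq\cL(y(t))<j_\epsilon$, so $u(t)$ never reaches the sphere. By Theorem \ref{main}, $u(t)\to u_s$. Conversely, if $u(t)\to u_s$, then $\cL(y(t))\to\ell=\cJ(u_s)$ and \eqref{trap} holds for $T$ large. Since \eqref{trap} is an open condition on $y_0$, the set of data for which $u(t)\to u_s$ is open.

If $y_0$ is close to $y_s$, then \eqref{trap} holds with $T=0$. For all $t\geq0$ we then have $\|u(t)-u_s\|_V<\epsilon$ and
\[\tfrac12\|\dot u\|^2+E(\phi-\Phi u,\dot\phi)\leq\cE(y_0)-\cJ(u_s).\]
As $\epsilon$ is arbitrarily small, $y_s$ is stable.

Suppose now that $u_s$ is not a local minimizer. Take $y_0=(\Phi u_0,0,u_0,0)$, with $u_0$ arbitrarily close to $u_s$ and $\cJ(u_0)<\cJ(u_s)$. On $\cN_+$ we have $\cJ=\ell\leq\cJ(u_0)$, so $u_s\notin\cN_+$. Therefore
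\[\liminf_{t\to\infty}\|u(t)-u_s\|_V\geq\mathrm{dist}_V(u_s,\cN\setminus\{u_s\})>0,\]
and $y_s$ is unstable.

\step{Proof of 2).}
Let $A$ be the self-adjoint operator on $L^2(\Omega)$ associated with the form $\langle\Delta u,\Delta w\rangle$ on $V$. Its domain $D(A)$ is compactly embedded in $V$. The equilibria are the solutions in $D(A)$ of
\[Au+f(u)-\Sigma u=p.\]
The left hand side is a $C^1$ Fredholm map of index $0$ between the separable spaces $D(A)$ and $L^2(\Omega)$. By the Sard--Smale theorem \cite{Sma}, its regular values form a residual set. If $p$ is a regular value, the derivative at each solution is onto, hence injective. The kernel of $\cJ''(u)$ is contained in $D(A)$, so it is trivial.

\step{Proof of 3).}
The set $\cN$ is discrete, hence countable. Since $\cN_+$ is connected, it reduces to one point and $u(t)$ converges. By 1), the data for which the limit is a strict local minimizer form an open set. By Baire's theorem, it is enough to show that, for each saddle $u_s$, the data for which $u(t)\to u_s$ form a meagre set.

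By Lemma \ref{mode}, we can choose $\varrho>1$ such that $M=M(1)$ has no spectrum on the circle of radius $\varrho$ and has some spectrum outside it. This gives an invariant splitting $\cY=\cY_1\oplus\cY_2$ with $\cY_1\neq\{0\}$. It also gives a number $\varrho_1>\varrho$ and an equivalent norm $|y|=\max(|y_1|,|y_2|)$ such that
\[|My_1|\geq\varrho_1|y_1|\ \mbox{ on }\cY_1,\qquad|My_2|\leq\varrho|y_2|\ \mbox{ on }\cY_2.\]
For $\delta>0$, consider the closed set
\[W_\delta=\{y_0\in\cY:\ \|u(t)-u_s\|_V\leq\delta\mbox{ for all }t\geq0\}.\]
Let $d(t)$ be the difference of two solutions issued from $W_\delta$, with deflections $u$ and $u'$. It solves the linearized system with the additional force $B(u-u')-f(u)+f(u')$. By {\bf(H4)}, the $L^2$ norm of this force is at most $c(\delta)\|u-u'\|_V$, where $c(\delta)\to0$ as $\delta\to0$. We fix $\delta$ so small that the Duhamel formula and Gronwall's lemma give
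\[|d(n+1)-Md(n)|\leq\tfrac12(\varrho_1-\varrho)\,|d(n)|\qquad\mbox{for all integers }n\geq0.\]
If $|d_2(n)|\leq|d_1(n)|$, it follows that
\[|d_2(n+1)|\leq\tfrac12(\varrho_1+\varrho)\,|d_1(n)|\leq|d_1(n+1)|.\]
Hence $d(0)\in\cY_1\setminus\{0\}$ would force $d(n)$ to grow exponentially. This is impossible, since both solutions are bounded. No two distinct points of $W_\delta$ differ by an element of $\cY_1$, so $W_\delta$ has an empty interior.

The maps $\cS(n)$ are continuous and open, so the sets $\cS(n)^{-1}(W_\delta)$ are closed and have an empty interior. Their union contains all the data for which $u(t)\to u_s$. These data thus form a meagre set.
\end{ProofOf}

\begin{thebibliography}{99}\footnotesize

\bibitem{BLW} A.~Balakrishna, I.~Lasiecka and J.~T. Webster, \emph{Elastic stabilization of an intrinsically unstable hyperbolic flow-structure interaction on the 3D half-space}, Math. Models Methods Appl. Sci., 33 (2023).

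\bibitem{Ball} J.~M. Ball, \emph{Global attractors for damped semilinear wave equations}, Discrete Contin. Dyn. Syst., 10 (2004), pp.~31--52.

\bibitem{Bol} V.~V. Bolotin, \emph{Nonconservative Problems of the Theory of Elastic Stability}, Pergamon, 1963.

\bibitem{CDLW} I.~Chueshov, E.~H. Dowell, I.~Lasiecka and J.~T. Webster, \emph{Nonlinear elastic plate in a flow of gas: recent results and conjectures}, Appl. Math. Optim., 73 (2016), pp.~475--500.

\bibitem{CL} I.~Chueshov and I.~Lasiecka, \emph{Von Karman Evolution Equations}, Springer, 2010.

\bibitem{CLW13} I.~Chueshov, I.~Lasiecka and J.~T. Webster, \emph{Evolution semigroups in supersonic flow-plate interactions}, J. Differential Equations, 254 (2013), pp.~1741--1773.

\bibitem{CLW14} I.~Chueshov, I.~Lasiecka and J.~T. Webster, \emph{Attractors for delayed, nonrotational von Karman plates with applications to flow-structure interactions without any damping}, Comm. Partial Differential Equations, 39 (2014), pp.~1965--1997.

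\bibitem{Dow} E.~H. Dowell, \emph{Aeroelasticity of Plates and Shells}, Noordhoff, 1975.

\bibitem{FHLT} A.~Favini, M.~A. Horn, I.~Lasiecka and D.~Tataru, \emph{Global existence, uniqueness and regularity of solutions to a von K\'arm\'an system with nonlinear boundary dissipation}, Differential Integral Equations, 9 (1996), pp.~267--294; addendum, 10 (1997).

\bibitem{HBW} P.~Hagerty, A.~M. Bloch and M.~I. Weinstein, \emph{Radiation induced instability}, SIAM J. Appl. Math., 64 (2004), pp.~484--524.

\bibitem{IKL} I.~S. Iohvidov, M.~G. Krein and H.~Langer, \emph{Introduction to the Spectral Theory of Operators in Spaces with an Indefinite Metric}, Akademie-Verlag, 1982.

\bibitem{JLSX} H.~Jia, B.~Liu, W.~Schlag and G.~Xu, \emph{Generic and non-generic behavior of solutions to defocusing energy critical wave equation with potential in the radial case}, Int. Math. Res. Not., 2017.

\bibitem{Kom} A.~Komech, \emph{Attractors of nonlinear Hamiltonian PDEs}, arXiv:1409.2009.

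\bibitem{KSK} A.~Komech, H.~Spohn and M.~Kunze, \emph{Long-time asymptotics for a classical particle interacting with a scalar wave field}, Comm. Partial Differential Equations, 22 (1997), pp.~307--335.

\bibitem{LW} I.~Lasiecka and J.~T. Webster, \emph{Feedback stabilization of a fluttering panel in an inviscid subsonic potential flow}, SIAM J. Math. Anal., 48 (2016), pp.~1848--1891.

\bibitem{LP} P.~D. Lax and R.~S. Phillips, \emph{Scattering Theory}, Academic Press, 1967.

\bibitem{Ryz} I.~Ryzhkova, \emph{Stabilization of von K\'arm\'an plate in the presence of thermal effects in a subsonic potential flow of gas}, J. Math. Anal. Appl., 294 (2004), pp.~462--481.

\bibitem{Sma} S.~Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math., 87 (1965), pp.~861--866.

\bibitem{Vav} A.~Vavasseur, \emph{Long time behaviour of interacting particles through a vibrating medium: comparison between the N-particle systems and the natural kinetic equation dynamics}, arXiv preprint, April 2019.

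\bibitem{Web} J.~T. Webster, \emph{Weak and strong solutions of a nonlinear subsonic flow-structure interaction: semigroup approach}, Nonlinear Anal., 74 (2011), pp.~3123--3136.

\end{thebibliography}

\end{document}
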